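# Knotted vortex tubes in rigid motion for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every embedded, non-circular closed curve that moves rigidly under the binormal flow is the limit of exact finite-energy solutions of the Euler equations in $\mathbb R^3$. Each solution is a thin tube bounded by a real-analytic vortex sheet. The flow is irrotational on both sides, and the tube translates and rotates without change of shape for all time. Every torus knot occurs, which realizes the knotted vortices proposed by Kelvin in 1875. If an irrotational background flow is allowed, every knot occurs.

## 1. Introduction

A vortex tube of circulation $2\pi$ and radius $\varepsilon\ll1$ in an ideal fluid is expected to follow the binormal flow
$$\partial_\tau\gamma=\gamma'\times\gamma'',\qquad \tau=\ell t,\qquad \ell=\tfrac12\log(1/\varepsilon),$$
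where primes are arclength derivatives. The *vortex filament conjecture* asks for exact Euler flows whose vorticity concentrates on a given solution of this flow.

The solutions that move without change of shape are the *Kida curves* [14]. They satisfy
$$\gamma''=V(\gamma)\times\gamma',\qquad|\gamma'|=1,\tag{1}$$
where $V$ is the Killing field generating the motion. Closed Kida curves realize all torus knots [12]. Kelvin [21] argued that such knotted vortices should exist in steady screw motion in an otherwise irrotational fluid.

### Previous results

* **Circles.** Thin vortex rings were constructed by Fraenkel [10] and many others, including Cao, Wan and Zhan [4], whose paper is our starting point. There are now results on uniqueness and stability [2], global continuation [20], global dynamics [11], and rings bounded by vortex sheets [17].
* **Helices.** These were desingularized by Dávila, del Pino, Musso and Wei [6]; see also [3]. As for rings, a continuous symmetry reduces the problem to two dimensions.
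* **General curves.** Jerrard and Seis [13] derived the binormal flow assuming that the vorticity stays concentrated. Del Pino, Juneman, Musso and Wei [7] recently proved the analogous conjecture for the Gross–Pitaevskii equation. They record circles and helices as the known cases for Euler.
* **Knots.** Enciso and Peralta-Salas [8] found steady Beltrami flows containing vortex tubes of any knot type. Their vorticity fills space and their energy is infinite. Convex integration gives very rough steady flows [5].

To my knowledge, no closed solution of the binormal flow other than the circle has been desingularized for Euler. We treat all embedded closed ones that move rigidly.

### Results

Let $V$ be a divergence-free field. A *sheet solution for $V$* consists of a solid torus $\Omega$, with boundary $\Sigma$ and outer normal $\mathbf n$, and a field $u\in L^2(\mathbb R^3)$ that is $C^1$ up to $\Sigma$ from each side, such that
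$$\begin{gathered}\operatorname{div}u=0,\quad\operatorname{curl}u=0\quad\text{off }\Sigma,\\ (u_\pm-V)\cdot\mathbf n=0,\quad |u_+-V|^2-|u_--V|^2=\text{const}\quad\text{on }\Sigma.\end{gathered}\tag{2}$$
The signs $+$ and $-$ denote the outside and the inside.

If $V$ is a Killing field with flow $g_t$, then $U(t)=(g_t)_*u$ is a finite-energy weak solution of the Euler equations. Indeed, off the sheet $\partial_tU=-\nabla(V\cdot U)$, so the equations hold with pressure $C_\pm+\frac12|V|^2-\frac12|U-V|^2$. By (2), the sheet moves with the fluid and the pressure is continuous for suitable constants $C_\pm$. Similarly, if $V$ is a harmonic gradient, then $u-V$ is a steady solution.

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $T=\gamma'$. Let $e_r(s,\theta)$ and $e_\theta=T\times e_r$ be the polar unit vectors in the normal planes. The notation $O^*(\varepsilon^b)$ means $O(\varepsilon^{b-\sigma})$ for every $\sigma>0$.

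**Theorem 1.** *Let $\gamma_*:\mathbb T\to\mathbb R^3$ be an embedded Kida curve, not a circle, with Killing field $V_*$. Let $w_*>0$ lie outside a fixed countable set. For every sufficiently small $\varepsilon$ there are a Killing field $V_\varepsilon$ and a sheet solution $(\Sigma_\varepsilon,u_\varepsilon)$ for $\ell V_\varepsilon$ with the following properties.*

1. *The surface $\Sigma_\varepsilon=\{\gamma_\varepsilon(s)+\varepsilon(1+\eta_\varepsilon(s,\theta))e_r\}$ is a real-analytic torus, and*
$$\|\gamma_\varepsilon-\gamma_*\|_{C^3}+|V_\varepsilon-V_*|=O(1/\ell),\qquad\|\eta_\varepsilon\|_{C^2}=O^*(\varepsilon^2).$$
2. *The circulation around the tube is $2\pi$. Uniformly on $\Sigma_\varepsilon$, we have $\varepsilon u_+=e_\theta+o(1)$ and $\varepsilon u_-=w_*T+o(1)$.*
3. *Let $\Gamma(\tau)$ be the binormal evolution of $\gamma_*$. For every $\tau\in\mathbb R$, in the sense of measures,*
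$$\operatorname{curl}U_\varepsilon(\tau/\ell)\rightharpoonup2\pi\,T\,\mathcal H^1|_{\Gamma(\tau)}.$$

**Corollary 2.** *Every torus knot type is realized by a rigidly moving, finite-energy Euler flow whose vorticity is supported on the boundary of an arbitrarily thin tube of that type, with nonzero circulation.*

**Theorem 3.** *Every knot type is realized by a steady Euler flow on $\mathbb R^3$ whose vorticity is supported on the analytic boundary of a thin tube of that type, with nonzero circulation. The velocity is an $L^2$ field plus the gradient of a harmonic polynomial.*

The vorticity in these theorems is a sheet, not a bounded function. We make no claim about smooth cores, stability, or filaments that change shape. The conjecture in those forms is not settled here.

### Method

Without symmetry, steady Euler flows on tori usually lead to small divisors. We avoid them by letting the fluid circulate around the tube outside and flow along it inside. The linearized pressure condition then has principal symbol
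$$\frac{(v_+\cdot\xi)^2+(v_-\cdot\xi)^2}{|\xi|},\qquad v=u-V,$$
which is elliptic because $v_+$ and $v_-$ are not parallel.

Two families of small eigenvalues remain. Long bending waves are controlled by the curve, through a transversality property that we prove for all non-circular closed Kida curves. Standing waves of wavelength comparable to $\varepsilon$ are avoided by tuning the axial flux. Avoiding resonances by a choice of parameter is an idea familiar from [16]. A nonlocal correction of the curve, followed by an approximation of arbitrary order, is also used in [7].

## 2. Regular equilibria

Let $\mathcal V$ be a finite-dimensional space of divergence-free polynomial fields. Let $\gamma_*:\mathbb T\to\mathbb R^3$ be an embedded solution of (1) with $V_*\in\mathcal V$. For $\dot V\in\mathcal V$ and $\xi'\cdot T_*=0$, the linearization of (1) is the normal field
$$\mathcal D(\xi,\dot V)=\xi''-\big(DV_*(\gamma_*)\xi+\dot V(\gamma_*)\big)\times T_*-V_*(\gamma_*)\times\xi'.$$
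We call $\gamma_*$ *regular* if every smooth periodic normal field equals $\mathcal D(\xi,\dot V)$ for some such pair with $\xi$ periodic.

We also allow a *symmetric case*. Let $S=\operatorname{diag}(1,-1,-1)$, and call $f$ symmetric if $f(-s)=Sf(s)$. In this case $\gamma_*$ is symmetric, $V(Sx)=-SV(x)$ for all $V\in\mathcal V$, and the definition is restricted to symmetric fields.

**Theorem 4.** *If $\gamma_*$ is regular in either sense, then conclusions 1 and 2 of Theorem 1 hold with $V_\varepsilon\in\mathcal V$.*

This is proved in Sections 3–7. We first deduce the other results.

**Proposition 5.** *After a rigid motion, every curve in Theorem 1 is regular in the symmetric sense, with $\mathcal V=\operatorname{span}\{\mathbf e,\mathbf e\times x\}$ and $\mathbf e=(0,0,1)$.*

*Proof.* **Step 1: integration.** If $V_*$ is constant, closed solutions of (1) are circles. So after a rigid motion and a temporary dilation,
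$$V_*=2\alpha\mathbf e+2\mathbf e\times x.$$
Consider solutions of $\gamma''=V\times\gamma'$ for fields of this form, with any constant speed $\nu$. Put $R=\gamma_1^2+\gamma_2^2$ and let $\varphi$ be the polar angle. Integration gives
$$\gamma_3'=c_1-R,\qquad R\varphi'=c_2+\alpha R,\qquad R'^2=4P(R),\tag{3}$$
where
$$P=\nu^2R-R(c_1-R)^2-(c_2+\alpha R)^2=-R^3+\sigma_1R^2+\sigma_2R-c_2^2 .$$
We use $(\alpha,c_2,\sigma_1,\sigma_2)$ as parameters, so that $c_1=(\sigma_1+\alpha^2)/2$.

Along $\gamma_*$ the function $R$ is periodic and nonconstant. It therefore oscillates between simple roots $0\le R_1<R_2$ of $P$, with minimal period $\omega$. After a screw motion and a shift of $s$, we have $\gamma(0)=(\sqrt{R_2},0,0)$. Then $\gamma$ is symmetric, by uniqueness for the ODE.

With this normalization, nearby parameters give an analytic family of symmetric solutions. They satisfy $\gamma(s+\omega)=g\gamma(s)$, where $g$ is the screw motion with shift and angle
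$$Z=\int_0^\omega(c_1-R)\,ds,\qquad\Phi=\int_0^\omega\Big(\alpha+\frac{c_2}R\Big)ds\pmod{2\pi}.$$
The second formula assumes $c_2\ne0$. Since $g$ is analytic in the parameters, the derivative formulas below extend to $c_2=0$ by continuity. At $\gamma_*$ we have $\nu=1$ and $Z=0$, so $c_1$ is the mean of $R$.

**Step 2: $dZ$ and $d\Phi$ are independent at $\gamma_*$.** Varying only $\alpha$ gives
$$(\delta Z,\delta\Phi)=\omega(\alpha,1).$$
Next take $\delta\alpha=0$, $\delta c_2=\sigma_2$ and $\delta P=-2c_2P'$. Then $\delta R=2c_2$, $\delta\omega=0$ and $\delta c_1=3c_2$. By (3),
$$\sigma_2/R-2c_2^2/R^2=-R-\tfrac12(\log R)'',$$
so this variation gives $(\delta Z,\delta\Phi)=\omega(c_2,-c_1)$.

Suppose the differentials are dependent. Then $dZ=\alpha\,d\Phi$ and $c_2=-\alpha c_1$. With $t=R-c_1$ and $\beta=c_1+\alpha^2$, we get
$$P=c_1+t-\beta t^2-t^3,\qquad \gamma_3'-\alpha\varphi'=-t(t+\beta)/R.$$
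Write integrals over a period as contour integrals around $[R_1,R_2]$, with $ds=dR/(2\sqrt P)$. Then
$$\delta\oint f\,ds=\oint\Big(\delta f-\frac{f\,\delta P}{2P}\Big)ds.$$
Put $I_j=\oint t^jP^{-1}ds$. Applying $dZ=\alpha\,d\Phi$ to variations of $\sigma_2$ and of $\sigma_1$ gives
$$I_2+\beta I_1=0,\qquad\omega+I_3+\beta I_2=0.\tag{4}$$
For a polynomial $A$ we have $\oint AP'P^{-1}ds=2\oint A'ds$. Take $A=1,t,t^2$, and use also $\oint PP^{-1}ds=\omega$ and $\oint tPP^{-1}ds=0$. This gives
$$I_0-2\beta I_1-3I_2=0,\qquad I_1-2\beta I_2-3I_3=2\omega,\qquad I_2-2\beta I_3-3I_4=0,$$
$$c_1I_0+I_1-\beta I_2-I_3=\omega,\qquad c_1I_1+I_2-\beta I_3-I_4=0.$$
The first two relations and (4) yield
$$I_0=I_2=-\beta I_1,\qquad I_3=I_1,\qquad\omega=(\beta^2-1)I_1.$$
In particular $I_1\neq0$. The fourth relation now gives $c_1\beta=1$. The third and fifth give $c_1=\beta$. Hence $\omega=0$, a contradiction.

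**Step 3: surjectivity.** Reparametrize the family by arclength and include its dilates. At $\gamma_*$ a dilation changes $\omega$ but neither $Z$ nor $\Phi$. So $(\Phi,Z,\omega)$ is a submersion on this family of symmetric solutions of (1), all with $V\in\mathcal V$.

Return to the original scale, where $2\pi=q\omega$ for an integer $q$. Differentiating the family gives symmetric solutions of $\mathcal D(\xi,\dot V)=0$ on $\mathbb R$. Their jumps $Y=\xi(\cdot+2\pi)-\xi$ are
$$Y=q\,(\delta\Phi\;\mathbf e\times\gamma_*+\delta Z\;\mathbf e-\delta\omega\;T_*),$$
with arbitrary coefficients.

Given a symmetric periodic normal field $f$, solve $\mathcal D(\xi,0)=f$ with zero Cauchy data at $0$. The solution is symmetric, and $\xi'\cdot T_*=0$ because $(\xi'\cdot T_*)'=f\cdot T_*$. A symmetric solution is periodic exactly when $(Y_2,Y_3,Y_1')$ vanishes at $-\pi$. For the three fields above, this triple equals
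$$(\gamma_1,0,-T_2),\qquad(0,1,0),\qquad(T_2,T_3,\gamma_1'').$$
The determinant is $\gamma_1\gamma_1''+T_2^2=R''/2$. It is nonzero because $R'(-\pi)=0$ and the roots are simple. So the jump can be cancelled. ∎

*Proof of Theorem 1.* Conclusions 1 and 2 follow from Proposition 5 and Theorem 4. The vorticity is the surface measure on $\Sigma_\varepsilon$ with density
$$\mathbf n\times(u_+-u_-)=\varepsilon^{-1}(T+w_*e_\theta+o(1)).$$
It converges to $2\pi T\mathcal H^1|_{\Gamma(0)}$. The flow of $\ell V_\varepsilon$ at time $\tau/\ell$ converges to that of $V_*$ at time $\tau$, which gives conclusion 3. ∎

*Proof of Corollary 2.* The required curves are known [12, 14]; here is a short construction. Let $0<p<q$ be coprime. In (3) take
$$P=(\delta^2-(R-1)^2)(R+\lambda),\qquad\lambda>0.$$
Let $c_1$ be the mean of $R$, and set $c_2=\sqrt{\lambda(1-\delta^2)}$ and $\alpha=\sqrt{2c_1-2+\lambda}$. Then $Z=0$, and $\nu^2>0$ because $P(1)>0$.

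As $\delta\to0$, we have $\Phi\to2\pi\sqrt{\lambda/(1+\lambda)}$ locally uniformly in $\lambda$. So for small $\delta$ some $\lambda$ gives $\Phi=2\pi p/q$.

On a half period $R$ is monotone, while $\gamma_3$ is strictly convex and vanishes at both ends. By symmetry, $(R,\gamma_3)$ traces a simple closed curve. Thus $\gamma$ is an embedded $(p,q)$ curve on a torus of revolution. Reflection gives the mirror image. Rescale and apply Theorem 1. ∎

*Proof of Theorem 3.* Take an analytic unit-speed curve $\gamma_0:\mathbb T\to\mathbb R^3$ of the given knot type, with an analytic orthonormal normal frame $e_1,e_2$. Every analytic normal field $Y$ is the restriction of $\nabla h$ for some function $h$ harmonic near the curve. To see this, apply the Cauchy–Kovalevskaya theorem on the strip $\gamma_0+te_1$, with value $t\,Y\cdot e_1$ and normal derivative $Y\cdot e_2$.

The choice $Y=T\times\gamma_0''$ gives $h_0$ such that $\gamma_0$ solves (1) with $V=\nabla h_0$. The range of $\mathcal D(\cdot,0)$ is closed and has finite codimension. Analytic normal fields are dense, so finitely many further harmonic gradients $\nabla h_1,\dots,\nabla h_d$ make $\mathcal D$ surjective.

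A function harmonic near a compact set with connected complement is a uniform limit there of harmonic polynomials [1, §2.6]. So we can approximate $h_0,\dots,h_d$ by harmonic polynomials in $C^4$ near $\gamma_0$. Closed unit-speed $H^3$ curves form a manifold (see Section 3). By the implicit function theorem, the transversal solution of (1) persists and stays transversal. Apply Theorem 4. ∎

## 3. The corrected filament equation

From now on $\gamma_*$ is regular. All objects are families indexed by $\varepsilon$. Each estimate holds for $\varepsilon$ below a threshold that may depend on the norm. Estimates proved for all families of a given kind are uniform, since one can choose a worst case for each $\varepsilon$. The parameter $w$ stays bounded.

We write $f\in\mathcal S^b$ if $f=O^*(\varepsilon^b)$ in $C^N(\mathbb T^2)$ for every $N$. We repeatedly use interpolation in the following form.

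**(I)** *Suppose a function is $O^*(\varepsilon^b)$ in one norm of a Sobolev scale and $O(\varepsilon^{-C})$ in all higher norms, with the exponent $C$ independent of the order. Then it is $O^*(\varepsilon^b)$ in all these norms. The same holds for operators. By the Landau–Kolmogorov inequality, it also holds for the $t$-derivatives of a Banach-valued function on $|t|\le1/\ell$.*

### Coordinates for the curve

Fix a smooth periodic normal frame $e_1,e_2=T_*\times e_1$ along $\gamma_*$. We identify $a=(a_1,a_2)$ both with the normal field $a_1e_1+a_2e_2$ and with the function $a_1(s)\cos\theta+a_2(s)\sin\theta$.

In the symmetric case we choose $e_1$ symmetric: transport $(1,0,0)$ in parallel from $s=0$, and rotate by an angle linear in $s$ to close up. We then restrict all scalar functions on $\mathbb T^2$ to be even under $(s,\theta)\mapsto(-s,-\theta)$.

By variation of constants, $\mathcal D$ has a linear right inverse $a\mapsto(\xi,\dot V)$ that gains two derivatives in every $H^N$ and $C^N$. For small $a$ define
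$$V=V_*+\dot V,\qquad T=\frac{T_*+\xi'+\mathbf c}{|T_*+\xi'+\mathbf c|},$$
where $\mathbf c\in\mathbb R^3$ is determined by $\int T=0$. This is possible because $\int(I-T_*\otimes T_*)$ is invertible. Let $\gamma$ be the primitive of $T$ with the same mean as $\gamma_*+\xi$.

Then $\gamma$ is closed, has unit speed and depends smoothly on $a$. Its derivative at $a=0$ is $\xi$. Gram–Schmidt gives a normal frame along $\gamma$, again written $e_1,e_2$.

Set
$$\Lambda=\varepsilon^{-3/5},\qquad|a|_N=\sum_{j=0}^N\Lambda^{-j}\|a\|_{C^{1+j}}.$$
We call $a$ *admissible* if $|a|_N\to0$ for every $N$. In that case $\gamma\to\gamma_*$ in $C^3$ and $\|\gamma\|_{C^{3+j}}=O(\Lambda^j)$.

### The Biot–Savart field

For $|h|\le\pi$ put
$$\Delta=\gamma(s+h)-\gamma(s),\qquad q=\frac{|h|}{|\Delta|},\qquad\bar\kappa=\int_0^1x\,\gamma''(s+xh)\,dx.$$
Define
$$\mathcal R(\gamma)=\frac12\int_{-\pi}^\pi\frac{q^3T(s+h)-T(s)}{|h|}\times\bar\kappa\,dh,\qquad
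\mu(K)=\frac12\int_{-\pi}^\pi\!\int_0^1x\,\frac{\cos(xhK)-1}{|h|}\,dx\,dh.$$
The function $\Delta/h=\int_0^1T(s+xh)\,dx$ stays away from zero. It is $C^1$ in $h$ with values in $H^N$ when $\gamma\in H^{N+2}$. Hence $a\mapsto\mathcal R(\gamma)$ is smooth near $0$ from $H^N$ to $H^N$, for $N\ge1$.

The symbol $\mu$ is even, Lipschitz and nonpositive, and $\mu(K)=-\frac12\log\langle K\rangle+O(1)$.

**Lemma 6.** *Let $a$ be admissible. At $x=\gamma(s)+\varepsilon e_r$, uniformly in $(s,\theta)$,*
$$\frac12\int_{\mathbb T}\frac{T(s')\times(x-\gamma(s'))}{|x-\gamma(s')|^3}\,ds'=\Big(\frac1\varepsilon+\frac{\gamma''\cdot e_r}2\Big)e_\theta+B_0(s)+O^*(\varepsilon),$$
*where $B_0=T\times(\ell+c_0+\mu(D_s))\gamma''+\mathcal R(\gamma)$ and $c_0=\frac12(\log2\pi-1)$.*

*Proof.* Let $J=1-\varepsilon\gamma''\cdot e_r$ and $d^2=\varepsilon^2+Jh^2$. Taylor's formula gives
$$|\varepsilon e_r-\Delta|^{-3}=q^3d^{-3}(1+O(\varepsilon|h|)),\qquad q^3T(s+h)=T+h\gamma''+O(h^2).$$
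So the numerator $T(s+h)\times\varepsilon e_r$ contributes
$$\frac\varepsilon2\,e_\theta\int_{-\pi}^\pi d^{-3}dh+O^*(\varepsilon)=\varepsilon^{-1}J^{-1/2}e_\theta+O^*(\varepsilon).$$

For the other numerator, $-q^3T(s+h)\times\Delta=h^2g(h)$ with $g=q^3T(s+h)\times\bar\kappa$. Here $g(h)=\frac12T\times\gamma''+O(h)$. Since
$$\int_{-\pi}^\pi h^2d^{-3}dh=4(\ell+c_0)+O^*(\varepsilon),$$
this part contributes
$$(\ell+c_0)\,T\times\gamma''+\frac12\int_{-\pi}^\pi\frac{g(h)-g(0)}{|h|}\,dh+O^*(\varepsilon).$$
The middle term is $\mathcal R(\gamma)+T\times\mu(D_s)\gamma''$. ∎

Let $M$ be the Fourier multiplier with symbol $1+\ell^{-1}\mu(\min\{|K|,\varepsilon^{-4/5}\})$. This symbol lies in $[\frac16,1]$, tends to $1$ pointwise, and has Lipschitz constant $O(1/\ell)$. For admissible $a$, the truncation changes $\mu(D_s)\gamma''$ by less than any power of $\varepsilon$. In particular $B_0=O(\ell)$ in $H^1(\mathbb T)$.

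Define $\mathcal B(a,w)$ as the pair of $e_1,e_2$ components of
$$M\gamma''-V(\gamma)\times T+\ell^{-1}\Big[\Big(c_0+\frac14-\frac{w^2}2\Big)\gamma''+\mathcal R(\gamma)\times T\Big].$$

**Lemma 7.** *For each $N\ge1$, the map $\mathcal B$ is smooth near $a=0$ from $H^N$ to $H^N$, with bounds uniform in $\varepsilon$, and $D_a\mathcal B$ has a uniformly bounded inverse there. It has a zero $a(w)$ that is $O(1/\ell)$ and uniformly Lipschitz in $w$, in every $H^N$.*

*Proof.* The bounds hold because $M$ is uniformly bounded. Also $\mathcal B(0,w)=O(1/\ell)$, and
$$D_a\mathcal B(0,w)\,a=a+\big(e_i\cdot(M-1)\xi''\big)_{i=1,2}+O(\ell^{-1}\|a\|_{H^N}).$$
Now $\xi''=a_1e_1+a_2e_2+\mathcal Ka$ with $\mathcal K$ compact. Since $M\to1$ strongly, $(M-1)\mathcal K\to0$ in norm. The commutators $[M,e_i]$ are $O(1/\ell)$. So $D_a\mathcal B(0,w)=M+o(1)$, and the inverse function theorem applies uniformly. By uniqueness in $H^1$, the zero does not depend on $N$. ∎

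## 4. The pressure jump

Rescale lengths by $1/\varepsilon$ and velocities by $\varepsilon$. The field $\ell V$ becomes $V^\varepsilon(x)=\varepsilon\ell V(\varepsilon x)$. For a small fixed $\delta$, use the coordinates
$$X_a(s,y)=\varepsilon^{-1}\gamma(s)+y_1e_1+y_2e_2,\qquad y=r(\cos\theta,\sin\theta),\quad r<3\delta/\varepsilon,$$
and put $z=s/\varepsilon$. The metric is
$$dr^2+r^2\big(d\theta+\varepsilon(e_1'\cdot e_2)\,dz\big)^2+J^2dz^2,\qquad J=1-\varepsilon r\,\gamma''\cdot e_r.\tag{5}$$
It differs from the *flat* metric $dr^2+r^2d\theta^2+dz^2$ by a relative error $O(\varepsilon r)$. Let $\chi$ be a smooth cutoff in $\varepsilon r$, equal to $1$ for $\varepsilon r\le\delta$ and to $0$ for $\varepsilon r\ge2\delta$.

All volume and surface measures are multiplied by $\varepsilon$, so that $dz$ becomes $ds$. For the mode $e^{i(m\theta+Ks)}$ put $k=\varepsilon K$. Let $H^n_\varepsilon$, with norm $\|\cdot\|_n$, be the Sobolev space on $\mathbb T^2$ with weight $\langle m,k\rangle^n$. For $n>1$,
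$$\|f\|_{L^\infty}\le C\varepsilon^{-1/2}\|f\|_n,\qquad\|fg\|_n\le C\varepsilon^{-1/2}\|f\|_n\|g\|_n.\tag{6}$$

Given $a$ and a small function $\eta$ on $\mathbb T^2$, let $\Omega=\{r<1+\eta\}$. We use the following objects.

* $\mathcal H\subset L^2(\mathbb R^3)$ is the closed space of fields that are curl-free in $\Omega$ and equal to $\nabla\phi$ outside, with $\phi\in L^6$.
* $B$ is the rescaled Biot–Savart field of $\gamma$ outside $\Omega$, and zero inside.
* $\tilde V$ is the rescaling of a compactly supported, divergence-free field that equals $\ell V$ on a fixed large ball and depends linearly on $\ell V$.
* $j$ is any divergence-free field in $\Omega$, tangent to $\Sigma$, with flux $\pi$ along the tube.

There is a unique $u\in B+\mathcal H$ such that
$$\int(u-\tilde V)\cdot h=w\int_\Omega j\cdot h\qquad\text{for all }h\in\mathcal H.\tag{7}$$
The right side depends only on $w$ and on the circulation of $h$ along the tube.

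The field $u$ is curl-free and divergence-free off $\Sigma$, with circulation $2\pi$ around the tube. The relative velocity $v=u-V^\varepsilon$ is tangent to $\Sigma$ on both sides and has flux $\pi w$ inside. So we obtain a sheet solution if
$$F(a,\eta,w):=\tfrac12\big(|v_+|^2-|v_-|^2\big)-\tfrac12(1-w^2)$$
vanishes as a function of $(s,\theta)$. In the symmetric case, uniqueness in (7) gives $u(Sx)=-Su(x)$, so $F$ is even.

**Lemma 8.** *Let $n\ge5/2$ be a half-integer.*

**(a)** *There are $N$ and $c>0$ such that $v_\pm$ and $F$ are smooth maps into $H^n_\varepsilon$ on the ball $|a|_N+\varepsilon^{-1/2}\|\eta\|_{n+1}<c$. With respect to this norm, they and their derivatives of each order are $O(\varepsilon^{-1})$. Also $v=O(\ell)$ in $H^{n+1/2}(\{r<3\}\setminus\Sigma)$.*

**(b)** *If $a$ is admissible and $\eta\in\mathcal S^2$, then replacing $\eta$ by $0$ changes $v_\pm$ by $O^*(\varepsilon^2)$ in $H^n_\varepsilon$.*

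**(c)** *Let $a,\eta\to0$ in $C^\infty$, and let $(\dot a,\dot\eta,\dot w)$ be bounded in $C^\infty$. Along $(a,\eta,w)+t(\dot a,\dot\eta,\dot w)$, $|t|\le1/\ell$, the functions $v_\pm$ and $F$ and all their $t$-derivatives lie in $\mathcal S^0$. The operator $D_\eta F:H^{n+1}_\varepsilon\to H^n_\varepsilon$ and all its $t$-derivatives are $O^*(1)$.*

*Proof.* A star denotes the configuration $a=\eta=0$. Extend $\eta$ to a function $E\eta$ of $(s,y)$ by multiplying each mode by $\chi_1(\langle m,k\rangle(r-1))$, where $\chi_1\in C_c^\infty(-\frac12,\frac12)$ and $\chi_1(0)=1$. This extension gains half a derivative, and it preserves boundedness in $C^\infty$. Define
$$\Psi(X_0(s,y))=(1-\chi)X_0(s,y)+\chi X_a\big(s,(1+E\eta)y\big),$$
and let $\Psi$ be the identity elsewhere. When $D\Psi$ is close to $I$, this is a diffeomorphism taking $\Omega_*$ to $\Omega$.

Let $\mathcal Y=H^{n+1/2}(\mathbb R^3\setminus\Sigma_*)$. Let $\mathcal A$ be the corresponding uniformly local space, defined with unit-scale cutoffs and the unnormalized measure. The surface $\Sigma_*$ has uniformly bounded geometry. Hence $\mathcal A$ is an algebra acting on $\mathcal Y$, with uniform constants.

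The orthogonal projection $\mathbb P$ onto $\mathcal H_*$ is uniformly bounded on $\mathcal Y$. Indeed, it has norm one on $L^2$. Locally $\mathbb Pf=\nabla\phi$ with $\Delta\phi=\operatorname{div}f$ and $\partial_{\mathbf n}\phi=f\cdot\mathbf n$, and we sum the squares of the local elliptic estimates.

Put
$$A=(\det D\Psi)\,D\Psi^{-1}D\Psi^{-\top},\qquad W=(\det D\Psi)\,D\Psi^{-1}\,\tilde V\circ\Psi.$$
The pullback $D\Psi^\top(u\circ\Psi)$ equals $B_*+h$ with $h\in\mathcal H_*$. We may take $j_*=T_*1_{\Omega_*}$, and (7) becomes
$$h=\big(I+\mathbb P(A-I)\big)^{-1}\,\mathbb P\,(W+wj_*-AB_*).\tag{8}$$
The Neumann series converges when $D\Psi-I$ is small in $\mathcal A$. The fields $B_*$, $j_*$ and $W$ are $O(\ell)$ in $\mathcal Y$.

In (a), $D\Psi$ is a smooth $\mathcal A$-valued function with uniformly bounded derivatives, and the derivatives of $W$ are $O(\ell)$ in $\mathcal Y$. So all derivatives of $h$ are $O(\ell)$ in $\mathcal Y$. Take traces and use (6).

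In (b), $D\Psi$ changes by $O^*(\varepsilon^2)$ in $\mathcal A$, and $W$ changes by $O^*(\varepsilon^2)$ in $\mathcal Y$. Apply (8).

For (c), let $\Theta_\sigma$ be the flow of $\chi\partial_s$ in the coordinates $X_0$. It preserves $\Omega_*$, so (8) also holds for $\Psi\circ\Theta_\sigma$. The differential of this map is smooth in $(t,\sigma)$ with values in $\mathcal A$, and has bounded derivatives.

Differentiating (8) at $\sigma=0$ shows that every $\partial_t^i\partial_s^l(v\circ\Psi)$ is $O(\ell)$ in $H^{n+1/2}(\{r<3\}\setminus\Sigma_*)$, for every $n$. Sobolev embedding in the variables $(s,y)$ gives pointwise bounds on all derivatives, and hence the first claim. Finally,
$$D_\eta h[\zeta]=\big(I+\mathbb P(A-I)\big)^{-1}\mathbb P\big(D_\eta W[\zeta]-D_\eta A[\zeta](B_*+h)\big).$$
The source is supported in $r<2$. By the pointwise bounds, it and its $t$-derivatives are $O^*(1)\|\zeta\|_{n+1}$ in $\mathcal Y$. The same bounds let us multiply the traces by $v_\pm$ without using (6). This proves the second claim. ∎

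## 5. Two expansions

In terms of modified Bessel functions, the Dirichlet-to-Neumann symbols of the flat cylinder are
$$\lambda_m^+(k)=-\frac{|k|K_m'(|k|)}{K_m(|k|)},\qquad\lambda_m^-(k)=\frac{|k|I_m'(|k|)}{I_m(|k|)}.$$
We use $\lambda_m^+$ only for $m\neq0$. The Bessel recurrences give $|m|\le\lambda_m^\pm\le|m|+|k|$.

Put $b_m(k)=k^2/\lambda_m^-(k)$, with $b_0(0)=2$. Since $\lambda_m^-\ge\lambda_0^-$, we have $b_m(k)\le C\langle k\rangle$. Let $L_0(w)$ be the multiplier with symbol
$$L_0(m,k;w)=\frac{m^2}{\lambda_m^+(k)}+w^2b_m(k)-1,$$
where the first term is zero for $m=0$.

For $\zeta\in H^{1/2}_\varepsilon$, let $\phi_\zeta$ be the flat harmonic function on $r>1$ with finite energy, zero $\theta$-mean, and $\partial_r\phi_\zeta=\partial_\theta\zeta$ at $r=1$. Its energy is $\langle\zeta,(m^2/\lambda_m^+)\zeta\rangle\le C\|\zeta\|_{1/2}^2$.

**Lemma 9.** *Let $a$ be admissible and $\eta=0$. If $\varphi\in L^6(\Omega^c)$ and $\nabla\varphi\in L^2(\Omega^c)$, then*
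$$\|\varphi\|_{L^2(\Sigma)}\le C\sqrt\ell\,\|\nabla\varphi\|_{L^2},\tag{9}$$
$$\int_{\Omega^c}\nabla(\chi\phi_\zeta)\cdot\nabla\varphi=\int_{\mathbb T^2}\zeta\,\partial_\theta\varphi+O^*(\varepsilon)\|\zeta\|_{1/2}\|\nabla\varphi\|_{L^2}.\tag{10}$$

*Proof.* At $r=\delta/\varepsilon$, the Sobolev and trace inequalities in the original scale give $\|\varphi\|_{L^2(\mathbb T^2)}\le C\|\nabla\varphi\|_{L^2}$. Integrate radially and use Cauchy–Schwarz to get (9).

Write $\phi=\phi_\zeta$, and let $\mathcal E(\rho)$ be its flat energy in $r>\rho$. By Wirtinger's inequality in $\theta$,
$$\mathcal E(\rho)=-\rho\int_{\mathbb T^2}\phi\,\partial_r\phi\,\big|_{r=\rho}\le-\frac\rho2\,\mathcal E'(\rho).$$
Hence $\mathcal E(\rho)\le\rho^{-2}\mathcal E(1)$, and so $\|r\nabla(\chi\phi)\|_{L^2}\le C\sqrt\ell\,\|\zeta\|_{1/2}$. By (5), we may therefore use the flat metric in (10).

In the flat metric we may subtract from $\varphi$ its $\theta$-mean. The difference of the two integrals in (10) is then
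$$\int\nabla\chi\cdot(\phi\nabla\varphi-\varphi\nabla\phi).$$
Since $|\nabla\chi|\le C/r$, Wirtinger's inequality bounds this by $C\mathcal E(\delta/\varepsilon)^{1/2}\|\nabla\varphi\|_{L^2}$. ∎

**Proposition 10.** *Let $a$ be admissible and $\eta\in\mathcal S^2$. Then, in $L^2(\mathbb T^2)$,*
$$v_+=e_\theta+O^*(\varepsilon),\qquad v_-=wT+O^*(\varepsilon),\qquad G:=F-2\varepsilon\ell\,\mathcal B(a,w)=O^*(\varepsilon^2).$$

*Proof.* We first expand $v_\pm$ for $\eta=0$.

**Inside.** The field
$$j_w=w(1+\varepsilon r\,\gamma''\cdot e_r)\,T+\frac{\varepsilon^2w(1-r^2)}{2J}\,(\gamma''')^\perp$$
is divergence-free by (5), where $\perp$ denotes the part normal to $T$. It is tangent to $\Sigma$ and has flux $\pi w$. The field
$$h=\big(w+\varepsilon\ell\,V(\gamma)\cdot T\big)\nabla z+\varepsilon\ell\,\nabla\big(r\,V(\gamma)\cdot e_r\big)$$
is curl-free. Since $\nabla z=T/J$, we have $h-V^\varepsilon-j_w=O^*(\varepsilon^2)$.

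By (7), the fields $v-j_w$ and $u-h$ are orthogonal in $L^2(\Omega)$. Their difference is $h-V^\varepsilon-j_w$. So $v-j_w=O^*(\varepsilon^2)$ in $L^2(\Omega)$. By Lemma 8(a) and (I) we may take traces:
$$v_-=w(1+\varepsilon\gamma''\cdot e_r)\,T+O^*(\varepsilon^2).\tag{11}$$

**Outside.** Write $u=B+\nabla\phi$ and $Y=B_0-\ell V(\gamma)$. Then $Y=O(\ell)$ in $H^1(\mathbb T)$. Let $\zeta$ be the part of $\varepsilon Y\cdot e_\theta$ with $|k|\le1$. Both the discarded part and $\partial_z\zeta$ are $O^*(\varepsilon^2)$ in $L^2$. By (7), Lemma 6 and (9),
$$\int_{\Omega^c}\nabla\phi\cdot\nabla\varphi=\int_\Sigma(B-V^\varepsilon)\cdot e_r\,\varphi=\int_{\mathbb T^2}\zeta\,\partial_\theta\varphi+O^*(\varepsilon^2)\|\nabla\varphi\|_{L^2}.$$
By (10), $\nabla(\phi-\chi\phi_\zeta)=O^*(\varepsilon^2)$ in $L^2$. Again (I), applied on $1<r<2$, lets us take traces.

Since $1\le\lambda_1^+\le1+|k|$, at $r=1$ we have $\partial_\theta\phi_\zeta=\zeta+O^*(\varepsilon^2)$ and $\partial_z\phi_\zeta=O^*(\varepsilon^2)$. Thus, in $L^2$,
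$$v_+=\Big(1+\frac\varepsilon2\gamma''\cdot e_r+2\varepsilon Y\cdot e_\theta\Big)e_\theta+\varepsilon(Y\cdot T)\,T+O^*(\varepsilon^2).\tag{12}$$

**Conclusion.** By Lemma 8(b), (11) and (12) also hold for $\eta\in\mathcal S^2$. They give the first two claims. By (I) and (6), it follows that $v_\pm$ are uniformly bounded. So we may square (11) and (12), and obtain
$$F=2\varepsilon\,e_r\cdot\Big[Y\times T+\Big(\frac14-\frac{w^2}2\Big)\gamma''\Big]+O^*(\varepsilon^2).$$
This is the last claim. ∎

For the unit circle, the bracket vanishes at the speed $\frac12(\log\frac8\varepsilon-\frac12-w^2)$. When $w=0$ this is Hicks' classical formula for a hollow core.

**Proposition 11.** *Let $a\to0$ in $C^\infty$ and $\eta\in\mathcal S^2$. For every $n$,*
$$D_\eta F(a,\eta,w)-L_0(w)=O^*(\varepsilon)\quad\text{as an operator }H^{n+1}_\varepsilon\to H^n_\varepsilon.$$
*Moreover $J\,D_\eta F(a,0,w)$ is symmetric in $L^2(\mathbb T^2)$.*

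*Proof.* By Lemma 8(c) we may take $\eta=0$. Write $L=D_\eta F$. By Proposition 10, Lemma 8(c) and (I),
$$v_+-e_\theta\in\mathcal S^1,\qquad v_--wT\in\mathcal S^1.\tag{13}$$

Let $u_\zeta\in\mathcal H$ be the derivative of $u$, at fixed points of space, under the normal displacement $\zeta$. Differentiate (7), using test fields that extend smoothly across $\Sigma$ from each side. The right side of (7) does not change, so
$$\int u_\zeta\cdot h=\int_\Sigma\zeta\,(v_+\cdot h_+-v_-\cdot h_-).\tag{14}$$
Tangential traces of curl-free fields are bounded in $H^{-1/2}_\varepsilon$ by their $L^2$ norms. So (14) holds for all $h\in\mathcal H$.

We have
$$L\zeta=v_+\cdot u_{\zeta,+}-v_-\cdot u_{\zeta,-}+\mathfrak a\zeta,\qquad\mathfrak a=\tfrac12\partial_{\mathbf n}(|v_+|^2-|v_-|^2).$$
By (14),
$$\int_\Sigma\zeta_2\,L\zeta_1=\int u_{\zeta_1}\cdot u_{\zeta_2}+\int_\Sigma\mathfrak a\,\zeta_1\zeta_2.$$
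The surface element is $J\,ds\,d\theta$, so $JL$ is symmetric.

For a field $v$ tangent to $\Sigma$,
$$\tfrac12\partial_{\mathbf n}|v|^2=-v\cdot(v\cdot\nabla)\mathbf n+\mathbf n\cdot(v\times\operatorname{curl}v).$$
Here $\operatorname{curl}v=O^*(\varepsilon^2)$, so (13) gives $\mathfrak a=-1+O^*(\varepsilon)$.

By (13), the right side of (14) equals
$$\int_{\mathbb T^2}\zeta\,(h_{+,\theta}-w\,h_{-,z})+O^*(\varepsilon)\|\zeta\|_{1/2}\|h\|_{L^2},$$
where the subscripts are the components of $h$ as a one-form.

Outside, (10) now gives $u_\zeta=\nabla(\chi\phi_\zeta)+O^*(\varepsilon)\|\zeta\|_{1/2}$. Taking $\varphi=\chi\phi_\zeta$ in (10) computes its energy.

Inside, $\|u_\zeta\|_{L^2(\Omega)}$ is the norm of the interior functional on closed one-forms. Passing to the flat metric changes this norm by a factor $1+O(\varepsilon)$. By separation of variables, the squared flat norm of $h\mapsto w\int\zeta h_z$ is $\langle\zeta,w^2b_m\zeta\rangle$. The constant mode comes from $h=dz$ and gives $b_0(0)=2$.

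Altogether,
$$\langle\zeta,(JL-L_0)\zeta\rangle=O^*(\varepsilon)\|\zeta\|_{1/2}^2.$$
By symmetry, and since $J-1\in\mathcal S^1$, we get $L-L_0=O^*(\varepsilon)$ from $H^{1/2}_\varepsilon$ to $H^{-1/2}_\varepsilon$. Lemma 8(c) and (I) finish the proof. ∎

## 6. Solving $F=0$

### Step 1: choice of the axial flux

We record three properties of the symbol.

* $L_0\ge\dfrac{m^2+w^2k^2}{|m|+|k|}-1$. So for $w>0$ we have $L_0\ge c\langle m,k\rangle$ outside a bounded set.
* $L_0(m,0)=|m|-1$ for $m\ne0$, and $L_0(0,0)=2w^2-1$.
* For $|m|=1$ and $k\to0$, we have $\lambda_1^+=1+k^2\log(1/|k|)+O(k^2)$. Hence $L_0\le-k^2$ for small $k$.

We require that $w_*^2\ne\frac12$, and that $w_*^2$ is not a critical value of any of the analytic functions $(1-m^2/\lambda_m^+)/b_m$ on $k>0$. This excludes a countable set. The symbol $L_0(\cdot\,;w_*)$ then has finitely many zeros $(m_i,k_i)$ with $k_i\ne0$, and all are simple in $k$.

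Split the modes into three classes, with projections $\Pi_B,\Pi_R,\Pi_E$:

* *bending* modes, with $|m|=1$ and $|K|\le\Lambda$;
* *resonant* modes, with $m=m_i$ and $|k-k_i|\le\varepsilon^{4/5}$ for some $i$;
* all other modes.

Note that $(\varepsilon\Lambda)^2=\varepsilon^{4/5}$. So there are $c,c'>0$ such that, on the third class,
$$|L_0(m,k;w)|\ge c\,\varepsilon^{4/5}\langle m,k\rangle\qquad\text{whenever }|w^2-w_*^2|\le c'\varepsilon^{4/5}.\tag{15}$$

The resonant space has dimension $O(\varepsilon^{-1/5})$. On it, the multiplier $b=b_m(k)$ lies between two positive constants. By Proposition 11, the matrix
$$A_R=\Pi_R\,J\,D_\eta F(a(w_*),0,w_*)\,\Pi_R$$
is symmetric. By the pigeonhole principle, some point of $[-c'\varepsilon^{4/5},c'\varepsilon^{4/5}]$ has distance at least a constant times $\varepsilon$ from the spectrum of $-b^{-1/2}A_Rb^{-1/2}$. We fix $w>0$ so that $w^2-w_*^2$ is this point. Then
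$$\big\|\big(A_R+(w^2-w_*^2)\,b\big)^{-1}\big\|=O(\varepsilon^{-1}).\tag{16}$$

### Step 2: approximate solutions of every order

We claim that for every integer $p\ge2$ there are $a,\eta$ with
$$a-a(w)\in\mathcal S^1,\qquad\eta\in\mathcal S^2,\qquad F(a,\eta,w)\in\mathcal S^p.\tag{17}$$

Let $a\to0$ in $C^\infty$, $\eta\in\mathcal S^2$ and $\dot a,\dot\eta\in\mathcal S^0$. Propositions 10 and 11, Lemmas 7 and 8(c), and (I) give
$$G\in\mathcal S^2,\qquad D_aG[\dot a]\in\mathcal S^2,\qquad(D_\eta F-L_0)\dot\eta\in\mathcal S^1.\tag{18}$$
For the middle claim, apply (I) first along the line $a+t\varepsilon^\sigma\dot a$, with $\sigma>0$ arbitrary, and then in $(s,\theta)$. In particular $(a(w),0)$ satisfies (17) with $p=2$.

Given (17), write $F=f_1+f_2$, where $f_1$ contains exactly the modes with $|m|=1$. Set
$$\dot a=-(2\varepsilon\ell\,D_a\mathcal B)^{-1}f_1\in\mathcal S^{p-1},\qquad\dot\eta=-L_0(m,0;w)^{-1}f_2\in\mathcal S^p.$$
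Since $|L_0(m,k)-L_0(m,0)|\le C|k|$, we have $L_0\dot\eta+f_2\in\mathcal S^{p+1}$. The quadratic Taylor remainder of $2\varepsilon\ell\mathcal B$ lies in $\mathcal S^{2p-1}\subset\mathcal S^{p+1}$. Integrating (18) along the segment gives
$$F(a+\dot a,\eta+\dot\eta,w)\in\mathcal S^{p+1}.$$
This proves the claim. Fix $(a,\eta)$ as in (17) with $p=10$, and fix $n=9/2$.

### Step 3: inversion off the bending modes

Let $L=D_\eta F(a,\eta,w)$. By Proposition 11, Lemma 8(c) and (I), the derivative of $D_\eta F(a,0,w)-L_0(w)$ in bounded smooth directions of $(a,w)$ is $O^*(\varepsilon)$. We have $a-a(w_*)\in\mathcal S^{4/5}$ and $w-w_*=O(\varepsilon^{4/5})$. By Lemma 8(c), the effect of $\eta$ is $O^*(\varepsilon^2)$. Hence
$$L=D_\eta F(a(w_*),0,w_*)+(w^2-w_*^2)\,b+O^*(\varepsilon^{9/5}).$$
The first operator on the right is $O(\varepsilon^{4/5})$ on resonant modes, and $J-1=O(\varepsilon)$. Therefore
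$$\Pi_RL\Pi_R=A_R+(w^2-w_*^2)\,b+O^*(\varepsilon^{9/5}).$$

By (15) and Proposition 11, the block $\Pi_EL\Pi_E$ has an inverse of norm $O(\varepsilon^{-4/5})$. All off-diagonal blocks of $L$ are $O^*(\varepsilon)$. So eliminating the third class of modes changes the resonant block by $O^*(\varepsilon^{6/5})=o(\varepsilon)$.

Put $\Pi=\Pi_R+\Pi_E$. By (16),
$$\|(\Pi L\Pi)^{-1}\|_{H^n_\varepsilon\to H^{n+1}_\varepsilon}=O(\varepsilon^{-1}).\tag{19}$$

### Step 4: the full linearization

For $f\in H^n_\varepsilon$ define $Qf=(\dot a,\dot\eta)$ by
$$\dot a=(2\varepsilon\ell\,D_a\mathcal B)^{-1}\Pi_Bf,\qquad\dot\eta=(\Pi L\Pi)^{-1}\Pi f.$$
Suppose $\|f\|_n\le1$. Lemma 7 gives $\|\dot a\|_{H^N}=O(\varepsilon^{-1}\Lambda^N)$ for $N\ge1$. The inequality $\|g\|_\infty^2\le C\|g\|_{L^2}\|g\|_{H^1}$ on $\mathbb T$ then gives, for every $N$,
$$|\dot a|_N=O(\varepsilon^{-1}\Lambda^{3/2})=O(\varepsilon^{-19/10}).\tag{20}$$

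So $a+t\varepsilon^{19/10}\dot a$ is admissible for $|t|\le1/\ell$. By Proposition 10, $G=O^*(\varepsilon^2)$ in $L^2$ along this line. Its $t$-derivatives are $O(\varepsilon^{-1})$ by Lemmas 7 and 8(a). By (I),
$$D_aG[\dot a]=O^*(\varepsilon^{1/10})\quad\text{in }L^2.$$
Also $D_aG[\dot a]=D_aF[\dot a]-\Pi_Bf$ is $O(\varepsilon^{-3})$ in every $H^{n'}_\varepsilon$. So the bound $O^*(\varepsilon^{1/10})$ holds in $H^n_\varepsilon$ too.

Thus, as operators on $H^n_\varepsilon$,
$$D_{(a,\eta)}F\circ Q=I+\mathcal N+O^*(\varepsilon^{1/10}),\qquad\mathcal N=\Pi_BL\,(\Pi L\Pi)^{-1}\Pi.$$
Here $\mathcal N^2=0$, and $\mathcal N=O^*(1)$ by (19) and Proposition 11. So $D_{(a,\eta)}F\circ Q$ is invertible, with inverse $O^*(1)$.

### Step 5: the nonlinear problem

By (19) and (20), $Q$ is $O(\varepsilon^{-2})$ into the norm of Lemma 8(a). So the map
$$f\mapsto F\big((a,\eta)+Qf,\;w\big)$$
is smooth on the ball $\|f\|_n\le\varepsilon^6$, with second derivative $O(\varepsilon^{-5})$. Its value at $0$ is $O^*(\varepsilon^{10})$, and its derivative there has inverse $O^*(1)$. The contraction principle gives a zero with $\|f\|_n=O^*(\varepsilon^{10})$.

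Undoing the scaling gives a sheet solution. The correction $Qf$ is $O^*(\varepsilon^8)$ in the norm of Lemma 8(a). So the estimates in conclusion 1 of Theorem 1 follow from Lemma 7, (17) and (6). Conclusion 2 follows from (13), Lemma 8(a,b) and (6).

## 7. Analyticity of the sheet

It remains to prove that $\Sigma$ is analytic. We flatten and reflect, in the spirit of [15].

The surface is $C^4$, since $\eta\in H^{11/2}$. Near a point of $\Sigma$, write $u_\pm=\nabla\phi_\pm$, and write $\Sigma$ as a graph over its tangent plane. Extend the graph function to a harmonic function $\psi$ on an upper half-ball. After subtracting a multiple of $y_3$, we have $\nabla\psi(0)=0$. Put
$$\varphi_\pm(y)=\phi_\pm\big(y_1,y_2,\pm y_3+\psi(y)\big).$$
The functions $(\varphi_+,\varphi_-,\psi)$ are $C^3$ up to the flat boundary near $0$. They solve an analytic second-order system, and (2) supplies three analytic first-order boundary conditions.

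Linearize at the origin and set $f_\pm=\dot\varphi_\pm-\partial_3\phi_\pm(0)\,\dot\psi$. The principal part is
$$\Delta f_\pm=\Delta\dot\psi=0\quad(y_3>0),$$
$$\pm\partial_3f_\pm=v_\pm\cdot\nabla\dot\psi,\qquad v_+\cdot\nabla f_+=v_-\cdot\nabla f_-\quad(y_3=0).$$
For a decaying solution with tangential frequency $\xi\ne0$, the boundary conditions give
$$f_\pm=\mp\frac{i\,v_\pm\cdot\xi}{|\xi|}\,\dot\psi,\qquad\big((v_+\cdot\xi)^2+(v_-\cdot\xi)^2\big)\dot\psi=0.$$
By conclusion 2, $v_+$ and $v_-$ span the tangent plane. So the solution vanishes, which is the complementing condition.

Morrey's theorem [18, §§6.7–6.8] states that a $C^3$ solution of an analytic second-order elliptic system, with analytic complementing boundary conditions on a flat boundary, is analytic up to that boundary. Hence $\Sigma$ is analytic, and $u$ is analytic up to $\Sigma$ from each side. This completes the proof of Theorem 4, and with it the proofs of Theorem 1, Corollary 2 and Theorem 3. ∎

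For background on vortex filaments and sheets see [19]. The approximation of three-dimensional vortex sheets by thin vortex layers is studied in [9].
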